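\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\varepsilon}
\def\HH{{\mathcal H}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The homeomorphism group of the pseudo-arc]{The homeomorphism group of the pseudo-arc is connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the group $\HH(P)$ of homeomorphisms of the pseudo-arc with the topology of uniform convergence, and prove that it is connected. This gives negative answers to Brechner's question whether $\HH(P)$ is totally disconnected and to a related question of Lewis. Furthermore, every neighborhood of the identity contains a nontrivial closed connected subgroup, and the space of all continuous self-maps of the pseudo-arc is connected. The perturbations in the proofs resemble window perturbations of interval maps.
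\end{abstract}

\maketitle

\section{Introduction}

The usual way to prove that a space of maps is connected is to join its elements by arcs. In this article we treat a space where nothing of the kind is possible: the group $\HH(P)$ of homeomorphisms of the pseudo-arc $P$. By a theorem of Lewis \cite{L83}, this group contains no nondegenerate continuum.

Brechner \cite{Br} studied the dimension of homeomorphism groups of curves in 1966. For the Menger curve the group is totally disconnected and one-dimensional \cite{Br,OT}. Brechner asked whether $\HH(P)$ is totally disconnected as well \cite[Problem~60]{Pe}. Lewis asked whether every connected set of continuous self-maps of $P$ which contains a homeomorphism is a single point \cite[Problem~66]{Pe}. The closest earlier results that we know are the theorem of Lewis quoted above and his theorem that every homeomorphism of $P$ is a composition of homeomorphisms arbitrarily close to the identity (see the survey \cite{L99}). Recent work on $\HH(P)$ concerns its conjugacy classes \cite{BM,PS}. To our knowledge, it was not known even whether $\HH(P)$ has positive dimension.

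Our main result is that $\HH(P)$ is connected (Theorem~\ref{thm:main}), so both questions have negative answers. In addition, $\HH(P)$ has arbitrarily small nontrivial closed connected subgroups (Corollary~\ref{cor:small}), and the space of all continuous self-maps of $P$ is connected (Corollary~\ref{cor:maps}).

Our perturbations resemble those in the work of Bobok, \v Cin\v c, Oprocha and Troubetzkoy \cite{BCOT} on interval maps. Their window perturbations replace the graph of $f$ over an interval $J$ by a folded graph spanning the same rectangle $J\times f(J)$. A window of continuously varying size is part of their proof that the Lebesgue measure-preserving maps form an arcwise connected space. We cover the graph of $g\in\HH(P)$ by disjoint windows $C\times g(C)$, where $C$ is a continuum, and perturb $g$ in all of them at once. Varying the windows no longer gives an arc of maps. However, the \emph{set} of all window perturbations changes gradually (Lemma~\ref{lem:cross}). We use this to push a separation of $\HH(P)$ into smaller and smaller windows until it contradicts continuity. The main difficulty is that a window may collapse in one direction only, and Proposition~\ref{prop:anchor} deals with this.

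Our second result is the tool that produces the perturbations. Extending work of Bing and Jones \cite{BJ}, Lewis \cite{L84,L85} lifted homeomorphisms through continuous decompositions into pseudo-arcs. We need lifts that are close to the identity, with an estimate that does not depend on the decompositions (Theorem~\ref{thm:lift}). We derive this from a theorem of Irwin and Solecki \cite{IS}.

The article is organized as follows. Section~\ref{sec:prelim} recalls the facts about the pseudo-arc that we use. Section~\ref{sec:lift} contains the lifting theorem. In Subsection~\ref{subsec:basic} we define window perturbations in $\HH(P)$, and in Subsection~\ref{subsec:bounded} we control how much they expand continua. In Section~\ref{sec:structure} we prove Theorem~\ref{thm:main} and its corollaries.

\section{Preliminaries}\label{sec:prelim}

Put $I:=[0,1]$. All maps are continuous, and we write $fg$ for a composition and $fC$ for the image of a set. A \emph{continuum} is a nonempty compact connected metric space; its metric is denoted by $d$. We write $\C(X)$ for the compact space of subcontinua of $X$, singletons included, with the Hausdorff metric $d_H$. The uniform metric on maps is $\rho$, and $B(g,\eps)$ is an open $\rho$-ball.

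For $h$ in the homeomorphism group $\HH(X)$ put $\|h\|:=\rho(h,\id)$. Then $\|h^{-1}\|=\|h\|=\rho(hg,g)$ and $\|gh\|\le\|g\|+\|h\|$. The metric $\tilde\rho(f,g):=\rho(f,g)+\rho(f^{-1},g^{-1})$ on $\HH(X)$ is complete and gives the same topology as $\rho$.

A nondegenerate continuum $X$ is \emph{chainable} if for every $\eps>0$ there are a surjection $\pi\colon X\to I$ and $\kappa>0$ such that $|\pi(x)-\pi(y)|<\kappa$ implies $d(x,y)<\eps$. It is \emph{hereditarily indecomposable} if any two intersecting subcontinua are comparable by inclusion. A \emph{pseudo-arc} is a continuum with both properties. A map is \emph{monotone} if its fibers are connected.

\begin{theorem}[Bing \cite{Bi}]\label{thm:bing}
All pseudo-arcs are homeomorphic. Nondegenerate subcontinua and nondegenerate monotone images of a pseudo-arc are pseudo-arcs.
\end{theorem}

\begin{theorem}[Irwin and Solecki \cite{IS}]\label{thm:IS}
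Let $X,Y$ be pseudo-arcs, let $Z$ be chainable, and let $\alpha\colon X\to Z$ and $\beta\colon Y\to Z$ be surjections. For every $\eps>0$ there is a homeomorphism $h\colon X\to Y$ with $\rho(\beta h,\alpha)<\eps$.
\end{theorem}

Let $X$ be a pseudo-arc. A \emph{Whitney map} is a map $\mu\colon\C(X)\to I$ which vanishes on singletons, is strictly increasing under inclusion, and has $\mu(X)=1$. Such maps exist, and they have the following standard properties \cite{Ke}.
\begin{itemize}
\item[(W1)] For $x\in X$ and $t\in I$ exactly one continuum $C\ni x$ has $\mu(C)=t$. It depends continuously on $(x,t)$.
\item[(W2)] For every $\eps>0$ there is $\eta>0$ such that $C\subset D$ and $\mu(D)-\mu(C)\le\eta$ imply $d_H(C,D)<\eps$.
\end{itemize}

\begin{definition}
A \emph{decomposition} of $X$ is a closed set $\D\subset\C(X)$ whose members are nondegenerate, are pairwise disjoint, and cover $X$. A decomposition $\D'$ \emph{strictly refines} $\D$ if each member of $\D'$ is a proper subset of a member of $\D$.
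\end{definition}

Let $q_\D(x)$ be the member of $\D$ containing $x$. The function $q_\D\colon X\to\D$ has a closed graph, so it is continuous. It is also monotone. Thus $\D$ is either $\{X\}$ or a pseudo-arc. Hereditary indecomposability gives:
\begin{itemize}
\item[(D)] Every subcontinuum of $X$ is contained in a member of $\D$ or is a union of members of $\D$.
\end{itemize}
By (W1), $\mu^{-1}(t)$ is a decomposition for $0<t\le1$. Likewise, if $\ell$ is a continuous function on $\D$ with $0<\ell(D)<\mu(D)$, then the continua $C\subset D\in\D$ with $\mu(C)=\ell(D)$ form a decomposition which strictly refines $\D$.

We fix a pseudo-arc $P$ and a Whitney map $\mu$ for it. The \emph{depth in $\D$} of a continuum $C\subset D\in\D$ is $\mu(D)-\mu(C)$. For $0<\tau<\min_\D\mu$, the continua of depth $\tau$ form a decomposition $\D^\tau$. Every continuum of depth at least $\tau$ lies in a member of $\D^\tau$.

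We call $v\in\HH(P)$ \emph{$\eps$-small} if $\|v\|<\eps$ and $|\mu(vC)-\mu(C)|<\eps$ for all $C\in\C(P)$. The $\eps$-small homeomorphisms form a neighborhood of the identity.

\section{Lifting homeomorphisms of decompositions}\label{sec:lift}

\subsection{Approximate lifts}

Call a continuum $Z\subset X\times Y$ \emph{full} if it projects onto both factors. The next two lemmas are variants of familiar mountain climbing and approximation arguments; compare \cite{BM,IS}.

\begin{lemma}\label{lem:full}
Let $X,Y$ be pseudo-arcs.
\begin{itemize}
\item[(a)] Any two full continua in $X\times Y$ intersect.
\item[(b)] Every open set $O$ containing a full continuum $Z$ contains the graph of a homeomorphism $X\to Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Take surjections $\alpha\colon X\to I$ and $\beta\colon Y\to I$ with small fibers, and put $\Pi:=\alpha\times\beta$.

(a) The $\Pi$-images of two full continua meet all four sides of $I^2$, so they intersect. The fibers of $\Pi$ can be made arbitrarily small, so the two continua are at distance zero.

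(b) We may assume $\Pi^{-1}(\Pi Z)\subset O$. Let $V$ be the component containing $\Pi Z$ of the open set $I^2\setminus\Pi((X\times Y)\setminus O)$. It is path connected and meets all four sides. Hence there is a path $(a,b)\colon I\to V$ with both $a$ and $b$ onto $I$.

By Theorem~\ref{thm:IS} there is $k\in\HH(X)$ with $a\alpha k$ close to $\alpha$. By the same theorem there is a homeomorphism $h\colon X\to Y$ with $\beta h$ close to $b\alpha k$. If both approximations are good enough, then $(\alpha,\beta h)$ takes values in $V$. The graph of $h$ then lies in $O$.
\end{proof}

\begin{lemma}\label{lem:image}
Let $X$ be a pseudo-arc and $\eps>0$. There is $\delta>0$ such that if $Y$ is a pseudo-arc, $f\colon Y\to X$ is a map, $E\in\C(X)$ and $d_H(fY,E)<\delta$, then some surjection $f'\colon Y\to E$ satisfies $\rho(f,f')<\eps$.
\end{lemma}

\begin{proof}
Choose $\pi\colon X\to I$ and $\kappa>0$ so that $|\pi(x)-\pi(y)|<2\kappa$ implies $d(x,y)<\eps$. Choose $\delta$ so that $d(x,y)<\delta$ implies $|\pi(x)-\pi(y)|<\kappa$. Corresponding endpoints of the intervals $J:=\pi fY$ and $J':=\pi E$ then differ by less than $\kappa$.

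If one of these intervals is a point, any surjection $Y\to E$ works, and one exists by Theorem~\ref{thm:bing}. Otherwise the increasing affine bijection $A\colon J\to J'$ moves points by less than $\kappa$. Theorem~\ref{thm:IS} gives a homeomorphism $f'\colon Y\to E$ with $\rho(\pi f',A\pi f)<\kappa$. Hence $\rho(\pi f',\pi f)<2\kappa$.
\end{proof}

For a homeomorphism $\varphi\colon\D\to\E$ between decompositions of $X$, write
$$\|\varphi\|:=\max_{D\in\D}d_H(D,\varphi(D)).$$

\begin{lemma}\label{lem:approx}
Let $X$ be a pseudo-arc and $\eps>0$. There is $\delta(\eps)>0$ with the following property. If $\varphi\colon\D\to\E$ is a homeomorphism between decompositions of $X$ with $\|\varphi\|<\delta(\eps)$, then for every $\gamma>0$ there is $h\in\HH(X)$ such that
$$\|h\|<\eps\quad\text{and}\quad d_H(hD,\varphi(D))\le\gamma\ \text{ for all }D\in\D.$$
For $\eps>2\diam X$ one can take $\delta(\eps)=\infty$.
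\end{lemma}

\begin{proof}
Let $\delta=\delta(\eps)$ be given by Lemma~\ref{lem:image} for $\eps/2$. If $\eps/2>\diam X$, that lemma holds with $\delta=\infty$. If $\D=\{X\}$, take $h=\id$. So assume that $\D$ and $\E$ are pseudo-arcs.

Fix a Whitney map $\nu$ for $X$ and $\lambda\in(0,1)$. Let $\D'$ consist of the continua $C\subset D\in\D$ with $\nu(C)=\lambda\nu(D)$, and let $p\colon\D'\to\D$ send $C$ to $D$. By (W2), for $\lambda$ close to $1$ we have $d_H(C,\varphi p(C))<\delta$ on $\D'$. Apply Theorem~\ref{thm:IS} to $\varphi p$ and the identity of $\E$. We get a homeomorphism $\psi\colon\D'\to\E$ with
$$\|\psi\|<\delta,\qquad\rho(\psi,\varphi p)<\gamma/2.$$

Let $\mathcal Z$ be the family of subcontinua of $\{(x,y):d(x,y)\le\eps/2\}$ whose two projections are $C$ and $\psi(C)$ for some $C\in\D'$. This family is closed in $\C(X\times X)$, so its union $Z$ is compact. For each $C$ there is such a continuum, namely the graph of a map given by Lemma~\ref{lem:image} for the inclusion of $C$. Any two of them with the same $C$ intersect, by Lemma~\ref{lem:full}(a). Thus $(x,y)\mapsto q_{\D'}(x)$ is a monotone map of the compact set $Z$ onto the continuum $\D'$. It follows that $Z$ is a continuum, and it is full in $X\times X$.

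On $Z$ we have $d(x,y)\le\eps/2$ and $q_\E(y)=\psi q_{\D'}(x)$. By Lemma~\ref{lem:full}(b) there is $h\in\HH(X)$ with $\|h\|<\eps$ and with $q_\E h$ as close to $\psi q_{\D'}$ as we wish.

For $D\in\D$ the diameter of the set $\psi q_{\D'}D\subset\E$ is positive and depends continuously on $D$. So we can require that $q_\E h$ is nonconstant on every $D$, and also that it is within $\gamma/2$ of $\psi q_{\D'}$. By (D), $hD$ is then a union of members of $\E$. Each of these members is within $\gamma$ of $\varphi(D)$, and hence so is their union.
\end{proof}

\subsection{Exact lifts}

Apart from the uniform estimate, the following theorem is due to Lewis \cite{L84,L85}. The passage from approximate to exact lifts is the back-and-forth argument known from proofs of the Effros theorem.

\begin{theorem}\label{thm:lift}
Let $X$ be a pseudo-arc. For every homeomorphism $\varphi\colon\D\to\E$ between decompositions of $X$ there is $h\in\HH(X)$ with $hD=\varphi(D)$ for all $D\in\D$. Moreover, for every $\eps>0$ there is $\delta>0$, independent of $\D$ and $\E$, such that $h$ can be chosen with $\|h\|<\eps$ whenever $\|\varphi\|<\delta$.
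\end{theorem}

\begin{proof}
We prove the second statement with $\delta=\delta(\eps/4)$. The first follows by taking $\eps$ large. For $a,b\in\HH(X)$ put
$$\omega(a,b):=\max_{D\in\D}d_H(aD,b\varphi(D)).$$
Suppose $\omega(a,b)<\delta(\eps')$. Lemma~\ref{lem:approx}, applied to $a\D$ and $b\E$, gives $u$ with $\|u\|<\eps'$ and $\omega(ua,b)$ arbitrarily small. Symmetrically, we can make $\omega(a,ub)$ arbitrarily small.

Start with $a_0=b_0=\id$ and $\eps_0=\eps/4$. Suppose that $\omega(a_n,b_n)<\delta(\eps_n)$. Choose $\eps_n'\le2^{-n-2}\eps$ so that $\|u\|<\eps'_n$ implies $\tilde\rho(ub_n,b_n)<2^{-n}$. Find $a_{n+1}=ua_n$ with
$$\|u\|<\eps_n,\qquad\omega(a_{n+1},b_n)<\delta(\eps_n').$$
Next choose $\eps_{n+1}\le2^{-n-3}\eps$ so that $\|u\|<\eps_{n+1}$ implies $\tilde\rho(ua_{n+1},a_{n+1})<2^{-n}$. Find $b_{n+1}=u'b_n$ with
$$\|u'\|<\eps_n',\qquad\omega(a_{n+1},b_{n+1})<\min\{\delta(\eps_{n+1}),2^{-n}\}.$$
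Both sequences are $\tilde\rho$-Cauchy. Their limits $a,b\in\HH(X)$ satisfy $\|a\|,\|b\|<\eps/2$ and $\omega(a,b)=0$. Take $h=b^{-1}a$.
\end{proof}

\begin{corollary}\label{cor:move}
Let $\E_1$ and $\E_2$ strictly refine a decomposition $\E$ of $P$. There is $v\in\HH(P)$ with $v\E_1=\E_2$ and $vE=E$ for all $E\in\E$. For every $\eps>0$ there is $\eta(\eps)>0$, independent of the decompositions, such that $v$ can be chosen $\eps$-small whenever all members of $\E_1$ and $\E_2$ have depth at most $\eta(\eps)$ in $\E$.
\end{corollary}

\begin{proof}
For $i=1,2$, the sets $q_{\E_i}E$ with $E\in\E$ form a decomposition of the pseudo-arc $\E_i$, and $E\mapsto q_{\E_i}E$ is a homeomorphism of $\E$ onto this decomposition. Identify $\E_1$ with $\E_2$ by Theorem~\ref{thm:bing} and apply the first part of Theorem~\ref{thm:lift}. We obtain a homeomorphism $\varphi\colon\E_1\to\E_2$ such that $C$ and $\varphi(C)$ always lie in the same member of $\E$.

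Let $v\in\HH(P)$ be a lift of $\varphi$. By (W2), $\|\varphi\|$ is uniformly small when the depths are small. So the estimate follows from the second part of Theorem~\ref{thm:lift}.
\end{proof}

\section{Window perturbations in $\HH(P)$}

\subsection{Basic properties of window perturbations}\label{subsec:basic}

For $g\in\HH(P)$ the function $C\mapsto\mu(C)\mu(gC)$ is a Whitney map. Hence for $0<t\le1$ the set
$$\D_t(g):=\{C\in\C(P):\mu(C)\mu(gC)=t\}$$
is a decomposition. The graph of $g$ is covered by the disjoint \emph{windows} $C\times gC$ with $C\in\D_t(g)$. We think of $\mu(C)$ and $\mu(gC)$ as the width and the height of a window, and of $t$ as its area. Width and height are both at least $t$. All areas below belong to $(0,1]$.

\begin{definition}
A homeomorphism $f\in\HH(P)$ is a \emph{window perturbation of $g$ of area $t$} if $fC=gC$ for every $C\in\D_t(g)$. The set of all such $f$ is denoted by $W_t(g)$.
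\end{definition}

The set $W_t(g)$ is closed, and $W_1(g)=\HH(P)$. Since $\D_t(g^{-1})=g\D_t(g)$, inversion maps $W_t(g)$ onto $W_t(g^{-1})$ and exchanges width with height.

\begin{lemma}\label{lem:basic}
Let $s\le t$.
\begin{itemize}
\item[(a)] If $f\in W_s(g)$, then $\D_t(f)=\D_t(g)$ and $W_t(f)=W_t(g)$.
\item[(b)] If $f\in W_t(g)$, then $W_s(f)\subset W_t(g)$. Each $C\in\D_s(f)$ lies in some $D\in\D_t(g)$, and then $fC\subset gD$ and
$$\mu(D)-\mu(C)\le1-s/t,\qquad\mu(gD)-\mu(fC)\le1-s/t.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Each $D\in\D_t(g)$ is a union of members of $\D_s(g)$, so $fD=gD$. Thus $\D_t(g)\subset\D_t(f)$. Both are decompositions, so they coincide, and $W_t(f)=W_t(g)$ follows.

(b) The inclusions follow from (a). The ratios $\mu(C)/\mu(D)$ and $\mu(fC)/\mu(gD)$ are at most $1$ and have product $s/t$. So each of them is at least $s/t$.
\end{proof}

\begin{lemma}\label{lem:cross}
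For every $g\in\HH(P)$ and every neighborhood $U$ of $g$ there is $\lambda<1$ such that $W_s(f)\cap U\ne\emptyset$ whenever $\lambda t\le s\le t$ and $f\in W_t(g)$.
\end{lemma}

\begin{proof}
Let $C\subset D$ be as in Lemma~\ref{lem:basic}(b). By (W2), both $d_H(C,D)$ and $d_H(fC,gD)$ tend to zero as $\lambda\to1$, uniformly in $s,t,f,C$. Since $g^{-1}$ is uniformly continuous, the same holds for $d_H(C,g^{-1}fC)$. Apply Theorem~\ref{thm:lift} to the homeomorphism $C\mapsto g^{-1}fC$ defined on $\D_s(f)$. For $\lambda$ close to $1$ we get a lift $h$ with $gh\in U$, and by construction $gh\in W_s(f)$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $t_{n+1}\le t_n$ and $g_{n+1}\in W_{t_n}(g_n)$ for all $n$. Assume that either
\begin{itemize}
\item[(i)] $\inf_nt_n>0$, or
\item[(ii)] $\max\{\mu(C)+\mu(g_nC):C\in\D_{t_n}(g_n)\}\to0$.
\end{itemize}
Then $\bigcap_nW_{t_n}(g_n)\ne\emptyset$.
\end{lemma}

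\begin{proof}
Let $D_n(x)$ be the member of $\D_{t_n}(g_n)$ containing $x$, and put $E_n(x):=g_nD_n(x)$. By Lemma~\ref{lem:basic} both sequences decrease; let $D(x)$ and $E(x)$ be their intersections. The numbers $\mu(D_n(x))$ and $\mu(E_n(x))$ converge uniformly in $x$. This follows from Lemma~\ref{lem:basic}(b) in case (i) and is assumed in case (ii). By (W2), $D_n\to D$ and $E_n\to E$ uniformly, so $D$ and $E$ are continuous.

If $y\in D(x)$, then $D_n(y)=D_n(x)$ for all $n$, so $D(y)=D(x)$ and $E(y)=E(x)$. If $y\notin D(x)$, then $D_n(y)\cap D_n(x)=\emptyset$ for some $n$, so $E(y)\cap E(x)=\emptyset$. The union of the sets $E(x)$ is compact, and it is dense by uniform convergence. Hence it equals $P$.

We claim that some $g\in\HH(P)$ satisfies $gD(x)=E(x)$ for all $x$. In case (ii) all these sets are singletons, and the formula defines a continuous bijection. In case (i) they are nondegenerate, so $D(x)\mapsto E(x)$ is a homeomorphism between decompositions and Theorem~\ref{thm:lift} applies.

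Now $g(x)\in E_n(x)$ for all $x$ and $n$. Thus $g$ maps each $C\in\D_{t_n}(g_n)$ into $g_nC$. Since $g$ is surjective and the sets $g_nC$ are disjoint, $gC=g_nC$.
\end{proof}

\subsection{Window perturbations with bounded expansion}\label{subsec:bounded}

Lemma~\ref{lem:limit} does not cover windows whose width tends to zero while their height does not. To exclude such windows we restrict the class of homeomorphisms. Fix $L\ge1$ and $r>0$, and put
\begin{gather*}
e(f,C):=\mu(fC)-L\mu(C)-r,\\
\Gamma:=\{f\in\HH(P):e(f,C)<0\text{ for all }C\in\C(P)\}.
\end{gather*}
We need a version of Lemma~\ref{lem:cross} which stays inside $\Gamma$, even when the limiting windows satisfy only the weak inequality $e\le0$.

\begin{definition}
Let $\Delta,m>0$. We call $f\in\HH(P)$ \emph{$(\Delta,m)$-steep} over a decomposition $\D$ if $e(f,D)\le0$ for all $D\in\D$, and $e(f,C)\le-m$ for all continua $C$ of depth at least $\Delta$ in $\D$.
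\end{definition}

The point of the next lemma is that $m'$ does not depend on $\Delta'$.

\begin{lemma}\label{lem:steep}
Let $f$ be $(\Delta,m)$-steep over $\D$. Put $\E:=f\D$, $\tau:=2L\Delta$ and $m':=\min\{m/2,L\Delta\}$, and assume $\tau<\min_\E\mu$. Let $0<\Delta'<\Delta$. Then the following holds for all sufficiently small $\theta>0$. If $v$ is $(m/2)$-small, preserves every member of $\E$, and satisfies $v\E^\theta=\E^\tau$, then $vf$ is $(\Delta',m')$-steep over $\D$.
\end{lemma}

\begin{proof}
The continua $C$ of depth at least $\Delta'$ in $\D$ form a compact set. On this set the depth of $fC$ in $\E$ is continuous and positive. Let $\theta$ be smaller than its minimum.

For $D\in\D$ we have $e(vf,D)=e(f,D)\le0$. If $C$ has depth at least $\Delta$, then $e(vf,C)\le-m+m/2$. If $C\subset D$ has depth between $\Delta'$ and $\Delta$, then $fC$ lies in a member of $\E^\theta$. Hence $\mu(vfC)\le\mu(fD)-\tau$, and
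$$e(vf,C)\le e(f,D)-\tau+L\Delta\le-L\Delta.$$
In both cases $e(vf,C)\le-m'$.
\end{proof}

\begin{proposition}\label{prop:anchor}
Suppose that $e(g,D)\le0$ for all $D\in\D_t(g)$. Then there is $g^*\in W_t(g)$ with the following property. For every $\eps>0$ there is $\xi>0$ such that
$$\Gamma\cap W_s(f)\cap B(g^*,\eps)\ne\emptyset$$
whenever $t-\xi<s\le t\le t'<t+\xi$ and $f\in\Gamma\cap W_{t'}(g)$.
\end{proposition}

\begin{proof}
Put $\D:=\D_t(g)$ and $\E:=g\D$, and let $\eta$ be as in Corollary~\ref{cor:move}. We construct $g_n\in W_t(g)$ and positive numbers $m_n,\eps_n,\Delta_n$ such that $g_n$ is $(\Delta_n,m_n)$-steep over $\D$ and
\begin{equation}\label{eq:constants}
\eps_n\le m_n/4,\qquad4L\Delta_n<\min\{\eta(\eps_n),t/2\}.
\end{equation}
The map $g^*$ will be the limit of the $g_n$.

\smallskip
\noindent{\bf I.} \emph{The first map.} Put $m_0:=r/2$, and choose $\eps_0$ and $\Delta_0$ satisfying \eqref{eq:constants}. The decompositions $g(\D^{\Delta_0})$ and $\mu^{-1}(\min\{r,t\}/2)$ strictly refine $\E$. Corollary~\ref{cor:move} gives $v$ which carries the first to the second and preserves the members of $\E$. Put $g_0:=vg$. If $C$ has depth at least $\Delta_0$, then $\mu(g_0C)\le r/2$, so $e(g_0,C)\le-m_0$.

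\smallskip
\noindent{\bf II.} \emph{The inductive step.} Put $\tau:=2L\Delta_n$ and $m_{n+1}:=\min\{m_n/2,L\Delta_n\}$. We perturb $g_n$ in two stages, which will make the limit injective. Choose $c>0$ such that
$$d(x,y)\ge2^{-n}\ \Longrightarrow\ d(g_n(x),g_n(y))\ge c.$$
Put $\zeta:=\min\{\eps_n,c/4\}$ and $\theta_0:=\min\{\tau,\eta(\zeta)\}$. By \eqref{eq:constants} and Corollary~\ref{cor:move}, there is an $\eps_n$-small $w$ which preserves the members of $\E$ and has $w\E^{\theta_0}=\E^\tau$. Choose $c_n>0$ such that
$$d(x,y)\ge c/2\ \Longrightarrow\ d(w(x),w(y))\ge c_n.$$

Only now choose $\eps_{n+1}\le\min\{\eps_n/2,c_n/16\}$ and $\Delta_{n+1}<\Delta_n$ satisfying \eqref{eq:constants}. Take $\theta\le\theta_0$ as in Lemma~\ref{lem:steep}, applied to $g_n$ with $\Delta'=\Delta_{n+1}$. Corollary~\ref{cor:move} gives a $\zeta$-small $u$ which preserves the members of $\E$ and has $u\E^\theta=\E^{\theta_0}$. Put
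$$g_{n+1}:=wug_n\in W_t(g).$$
The homeomorphism $wu$ is $2\eps_n$-small, $2\eps_n\le m_n/2$, and $wu\E^\theta=\E^\tau$. By Lemma~\ref{lem:steep}, $g_{n+1}$ is $(\Delta_{n+1},m_{n+1})$-steep. Since $\|u\|<c/4$, we also have
\begin{equation}\label{eq:inj}
d(x,y)\ge2^{-n}\ \Longrightarrow\ d(g_{n+1}(x),g_{n+1}(y))\ge c_n.
\end{equation}

\smallskip
\noindent{\bf III.} \emph{The limit.} We have $\rho(g_{n+1},g_n)<2\eps_n$. So $g_n$ converges uniformly to a surjection $g^*$, and $\rho(g^*,g_n)\le4\eps_n$. In particular $\rho(g^*,g_{n+1})\le c_n/4$, and \eqref{eq:inj} shows that $g^*$ is injective. Hence $g^*\in\HH(P)$, and $g^*\in W_t(g)$ because this set is closed.

\smallskip
\noindent{\bf IV.} \emph{The required property.} Given $\eps$, fix $n$ with $6\eps_n<\eps$. Let $s,t',f$ be as in the statement. By Lemma~\ref{lem:basic}, $W_{t'}(g)=W_{t'}(g_n)$. Using Lemma~\ref{lem:cross} for $g_n$, we can choose $\xi$, independently of $s,t',f$, so small that:
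\begin{itemize}
\item $s>t/2$ and $1-t/t'\le\Delta_n$;
\item there is $f_1\in W_s(f)$ for which $f_1g_n^{-1}$ is $\eps_n$-small.
\end{itemize}

We claim that $f_1$ is $(2\Delta_n,m_n/2)$-steep over $\D_s(f)$. For $D_1\in\D_s(f)$ we have $e(f_1,D_1)=e(f,D_1)<0$. Let $C\subset D_1$ have depth at least $2\Delta_n$, and let $D\in\D$ meet $C$. Then $D$ and $D_1$ lie in the same $D'\in\D_{t'}(g)$. By Lemma~\ref{lem:basic}(b),
$$\mu(D)\ge\mu(D')-\Delta_n\ge\mu(D_1)-\Delta_n\ge\mu(C)+\Delta_n.$$
So $C\subset D$, with depth at least $\Delta_n$ in $\D$. Therefore $e(f_1,C)\le-m_n+\eps_n\le-m_n/2$, which proves the claim.

By compactness there is $\Delta'\in(0,2\Delta_n)$ such that
\begin{equation}\label{eq:margin}
e(f,D_1)+L\Delta'<0\quad\text{for all }D_1\in\D_s(f).
\end{equation}
Apply Lemma~\ref{lem:steep} to $f_1$, $\D_s(f)$ and $\Delta'$. Here $\tau=4L\Delta_n$, which by \eqref{eq:constants} is smaller than both $s$ and $\eta(\eps_n)$. So Corollary~\ref{cor:move} provides an $\eps_n$-small $v$ as required in that lemma; recall that $\eps_n\le m_n/4$. Then $f_2:=vf_1$ belongs to $W_s(f)$, and $\rho(f_2,g^*)<6\eps_n<\eps$.

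It remains to check that $e(f_2,C)<0$ for every continuum $C$. By (D) there are three cases.
\begin{itemize}
\item If $C$ has depth at least $\Delta'$ in $\D_s(f)$, this follows from Lemma~\ref{lem:steep}.
\item If $C\subset D_1\in\D_s(f)$ has smaller depth, then $e(f_2,C)\le e(f,D_1)+L\Delta'$, which is negative by \eqref{eq:margin}.
\item If $C$ is a union of members of $\D_s(f)$, then $f_2C=fC$, and $f\in\Gamma$.
\end{itemize}
Thus $f_2\in\Gamma$.
\end{proof}

\section{Topological structure of $\HH(P)$}\label{sec:structure}

\subsection{$\HH(P)$ is connected}

The choice of almost minimal elements in the next proof follows the ordering principle of Brezis and Browder \cite{BB}.

\begin{lemma}\label{lem:shrink}
Suppose that $W_t(g)$ is the union of disjoint, nonempty, relatively open sets $U_0$ and $U_1$, and let $r>0$. There are $s\le t$ and $f\in W_t(g)$ such that $W_s(f)$ meets both $U_0$ and $U_1$, and
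$$\mu(fC)<2r\quad\text{for all }C\in\D_s(f).$$
The same statement holds with $\mu(C)$ in place of $\mu(fC)$.
\end{lemma}

\begin{proof}
The second statement follows from the first by inversion. For the first, pick a homeomorphism in each of $U_0$ and $U_1$. Both send all sufficiently small continua to continua with $\mu<r$. So we can choose $L\ge1$ such that both belong to the set $\Gamma$ defined by $L$ and $r$.

Call a pair $(s,f)$ \emph{split} if $s\le t$, $f\in\Gamma\cap W_t(g)$, and $\Gamma\cap W_s(f)$ meets both $U_0$ and $U_1$. By the choice of $L$ there is a split pair $(t_0,f_0)$ with $t_0=t$.

If $f\in\Gamma$ and $\mu(fC)\ge2r$, then $\mu(C)>r/L$, and so $\mu(C)\mu(fC)>2r^2/L$. Hence any split pair with $s\le2r^2/L$ proves the lemma. Assume for a contradiction that there is none.

Given a split pair $(t_n,f_n)$, put
$$\sigma_n:=\inf\{s:(s,f)\text{ is split},\ s\le t_n,\ f\in W_{t_n}(f_n)\}.$$
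Among the pairs appearing here choose $(t_{n+1},f_{n+1})$ with $t_{n+1}<\sigma_n+2^{-n}$. By Lemma~\ref{lem:basic} these families of pairs decrease, so
$$2r^2/L\le\sigma_n\le\sigma_{n+1}\le t_{n+1}\le t_n.$$
Thus $\sigma_n$ and $t_n$ have a common limit $t_\infty>0$. By Lemma~\ref{lem:limit}(i) and Lemma~\ref{lem:basic}(a), there is $h$ with $W_{t_n}(h)=W_{t_n}(f_n)$ for all $n$.

By (W1), each $D\in\D_{t_\infty}(h)$ is a limit of continua $D_n\in\D_{t_n}(h)$. For these, $e(h,D_n)=e(f_n,D_n)<0$. Hence $e(h,D)\le0$, and Proposition~\ref{prop:anchor} gives a homeomorphism $h^*\in W_{t_\infty}(h)\subset W_t(g)$. Say $h^*\in U_0$, and choose $\eps>0$ with $B(h^*,\eps)\cap W_t(g)\subset U_0$.

Take $n$ large, put $s:=\sigma_n-2^{-n}>0$, and pick $f\in U_1\cap\Gamma\cap W_{t_n}(h)$. We have $s\le t_\infty\le t_n$, and both outer terms tend to $t_\infty$. By Proposition~\ref{prop:anchor}, the set $\Gamma\cap W_s(f)$ meets $B(h^*,\eps)$, so it meets $U_0$. It also contains $f\in U_1$. Thus $(s,f)$ is split, with $f\in W_{t_n}(f_n)$ and $s<\sigma_n$. This contradicts the definition of $\sigma_n$.
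\end{proof}

\begin{theorem}\label{thm:main}
Every set $W_t(g)$ is connected. In particular, the group $\HH(P)=W_1(\id)$ is connected.
\end{theorem}

\begin{proof}
Suppose that $U_0$ and $U_1$ form a separation of $W_t(g)$. Starting from $(t_0,g_0)=(t,g)$, apply the two statements of Lemma~\ref{lem:shrink} alternately, with $r\to0$. We obtain $t_{n+1}\le t_n$ and $g_{n+1}\in W_{t_n}(g_n)$ such that every $W_{t_n}(g_n)$ meets both $U_0$ and $U_1$.

By Lemma~\ref{lem:basic}(b), the largest width and the largest height of the windows never increase. So both tend to zero. Lemma~\ref{lem:limit}(ii) gives $h\in\bigcap_nW_{t_n}(g_n)$. Every $f\in W_{t_n}(g_n)$ satisfies
$$\rho(f,h)\le\max\{\diam g_nC:C\in\D_{t_n}(g_n)\},$$
and the right-hand side tends to zero by (W2). So $h$ lies in the closures of both $U_0$ and $U_1$, a contradiction.
\end{proof}

\subsection{Small subgroups and the space of all maps}

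\begin{corollary}\label{cor:small}
Every neighborhood of the identity in $\HH(P)$ contains a nontrivial closed connected subgroup.
\end{corollary}

\begin{proof}
The set $W_{s^2}(\id)$ is the closed subgroup of homeomorphisms which preserve each continuum $C$ with $\mu(C)=s$. It is connected by Theorem~\ref{thm:main}, and it shrinks to the identity as $s\to0$. It is nontrivial by Corollary~\ref{cor:move}, applied to $\mu^{-1}(s/2)$ and $\mu^{-1}(s/3)$.
\end{proof}

\begin{corollary}\label{cor:maps}
The space of continuous surjections of $P$ and the space of all continuous self-maps of $P$ are connected.
\end{corollary}

\begin{proof}
For $E\in\C(P)$ let $S(E)$ be the set of maps of $P$ onto $E$. If $E$ is a point, so is $S(E)$. Otherwise the homeomorphisms $P\to E$ form a connected set by Theorem~\ref{thm:main}, and this set is dense in $S(E)$ by Theorem~\ref{thm:IS}. So every $S(E)$ is connected.

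The sets $S(E)$ are the fibers of the continuous surjection $f\mapsto fP$ from the space of all self-maps onto $\C(P)$. This surjection is open by Lemma~\ref{lem:image}, and $\C(P)$ is connected by (W1). Hence its domain is connected.
\end{proof}

Theorem~\ref{thm:main} shows that $\dim\HH(P)\ge1$. Brechner also asked whether this dimension is infinite \cite[Problem~64]{Pe}. Our argument does not decide that question.

\end{document}
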